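\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\br}{\underline{R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The complexity of commuting extensions of two matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any field, deciding whether two matrices have a commuting
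extension of a given size is polynomial-time equivalent to deciding whether a
system of polynomial equations has a solution. Our construction also shows
that border rank is NP-hard for tensors with only three slices. In both cases
it is already hard to decide whether Strassen's commutator bound is attained.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a vector space of dimension $n$ over a field $K$, and let
$X_1,\dots,X_p\in\End(V)$. A {\it commuting extension} of size $r$ of this
tuple consists of a vector space $H$ of dimension $r-n$ and pairwise commuting
endomorphisms of $V\op H$ of the form
$$
\widetilde X_i=\begin{pmatrix}X_i&B_i\\ C_i&D_i\end{pmatrix}.
$$
Two extensions are {\it equivalent} if they differ by a change of basis
in $H$.

\smallskip

Commuting extensions occur in Strassen's lower bounds for tensor rank
\cite{Str} and in the construction of cubature formulas \cite{DST}. In both
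settings one wants $r$ to be as small as possible. The value $r=2n$ can always
be achieved, since any two matrices of the form
$\left(\begin{smallmatrix}X&-X\\X&-X\end{smallmatrix}\right)$ have product
zero. In the other direction there is {\it Strassen's bound}
\begin{equation}\label{bound}
r\geq n+\tfrac12\rank [X_i,X_j].
\end{equation}

Methods for finding a smallest extension are known in special cases. Pairs
with $r=n+1$ are treated by Kaliuzhnyi-Verbovetskyi, Spitkovsky and Woerdeman
\cite{KSW}. For $p\geq3$ and $r\leq 4n/3$, Koiran \cite{Ko2} proves uniqueness
and gives an efficient algorithm, under a genericity hypothesis that includes
equality in \eqref{bound}. These results leave the worst-case complexity open.
We determine it for every $p\geq 2$ and every field. Theorem \ref{main} and
corollary \ref{complete} say the following:

\smallskip

{\it From a system of polynomial equations with integer coefficients one can
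compute, in polynomial time, two integer matrices whose commuting extensions
over $K$ attaining Strassen's bound correspond bijectively, up to equivalence,
to the solutions of the system in $K$. The commuting extension problem for two
matrices is therefore polynomial-time equivalent to polynomial feasibility
over $K$. In particular it is NP-hard.}

\smallskip

The analogous equivalence for tensor rank is due to Schaefer and
\v Stefankovi\v c \cite{SS} and to Shitov \cite{Sh}, following H\aa stad's
proof of NP-hardness \cite{Ha}. Tensor rank corresponds to extensions by
{\it diagonalizable} matrices \cite{Ko1}. We impose no such condition, and the
number of matrices stays fixed.

For two matrices, arbitrary commuting extensions are instead related to the
border rank of the tensor with slices $1,X_1,X_2$. Our construction remains
valid after passing to limits, and we obtain a second result
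(corollary \ref{borderhard}):

\smallskip

{\it Over any algebraically closed field, it is NP-hard to decide whether the
border rank of a $3\times n\times n$ tensor equals Strassen's lower bound.}

\smallskip

Three slices is the least possible number here, as the border rank of a tensor
with two slices is the largest rank of its flattenings, see \cite{LW}. For a
different closure problem, the border completion rank, NP-hardness was proved
in \cite{BIJL}.

The main point of the proof is that, for suitable pairs, an extension attaining
\eqref{bound} amounts to a common invariant subspace of two auxiliary
operators, subject to an open condition. To encode equations in invariant
subspaces we adapt Reineke's realization of projective varieties as quiver
Grassmannians \cite{Re}.

Our matrices are nilpotent, so the following question, which is the relevant
one for cubature, is not answered here: {\it Does the problem remain hard when
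the matrices and their extensions are required to be real symmetric?}

\subsection{Overview}
Section \ref{review} recalls the equations of a commuting extension and their
relation to secant varieties. In \S\ref{equality} we study the case of equality
in Strassen's bound and translate it into a problem on invariant subspaces.
The main theorem is stated in \S\ref{statement}, and its consequences for
complexity and for defining equations are drawn in \S\ref{consequences}. The
construction that completes its proof occupies \S\ref{construction}.

\section{Commuting extensions and secant varieties}\label{review}

\subsection{The block equations}
From now on we consider a pair $(X,Y)$ and write $\Omega=XY-YX$. The matrices
$$
\widetilde X=\begin{pmatrix}X&B_1\\ C_1&D_1\end{pmatrix},\qquad
\widetilde Y=\begin{pmatrix}Y&B_2\\ C_2&D_2\end{pmatrix}
$$
commute if and only if
\begin{align}
\Omega&=B_2C_1-B_1C_2,\label{e11}\\
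XB_2-YB_1&=B_2D_1-B_1D_2,\label{e12}\\
C_1Y-C_2X&=D_2C_1-D_1C_2,\label{e21}\\
C_1B_2-C_2B_1&=D_2D_1-D_1D_2.\label{e22}
\end{align}
Equation \eqref{e11} gives $\rank\Omega\leq 2\dim H$, which is \eqref{bound}.
We let $\cE_r\subset\End(V)^2$ denote the set of pairs having a commuting
extension of size $r$. Adding a zero row and column shows that
$\cE_r\subset\cE_{r+1}$.

\subsection{Border rank}
In this subsection $K$ is algebraically closed. Let
$\sigma_r\subset K^3\ot V\ot V^*$ be the Zariski closure of the set of sums of
$r$ decomposable tensors. It is the cone over the $r$-th secant variety of
$\PP^2\times\PP^{n-1}\times\PP^{n-1}$. The {\it border rank} $\br(\tau)$ is the
least $r$ with $\tau\in\sigma_r$. Fix a basis $a_0,a_1,a_2$ of $K^3$ and put
$$
\tau(X,Y)=a_0\ot 1+a_1\ot X+a_2\ot Y.
$$

We will use the theorem of Motzkin--Taussky and Gerstenhaber \cite{MT,Ge} that
the variety of pairs of commuting $r\times r$ matrices is irreducible. It
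implies that simultaneously diagonalizable pairs are dense in this variety.

The next statement is not new. One direction is Strassen's argument \cite{Str},
and the other is the use of the density theorem made by Landsberg and Manivel
\cite{LM}. See also \cite{Ko1,GKO}.

\begin{proposition}\label{border}
For $r\geq n$, one has $\br(\tau(X,Y))\leq r$ if and only if
$(X,Y)\in\overline{\cE_r}$.
\end{proposition}

\begin{proof}
The tensors $\sum_{j=1}^r(a_0+x_ja_1+y_ja_2)\ot b_j\ot c_j$ are dense in
$\sigma_r$. The slices of such a tensor are $\tau_0=PQ$, $\tau_1=P\Delta_1Q$
and $\tau_2=P\Delta_2Q$, where $Q:V\to K^r$, $P:K^r\to V$, and the $\Delta_i$
are diagonal. Suppose that $\tau_0$ is invertible. Then $K^r=QV\op\ker P$, and
if $V$ is identified with $QV$, the pair $(\Delta_1,\Delta_2)$ is a commuting
extension of $(\tau_0^{-1}\tau_1,\tau_0^{-1}\tau_2)$. By continuity, this last
pair lies in $\overline{\cE_r}$ for every $\tau\in\sigma_r$ with $\tau_0$
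invertible.

Conversely, if $(\widetilde X,\widetilde Y)$ is a commuting pair of size $r$,
then $\br(\tau(\widetilde X,\widetilde Y))\leq r$ by the density theorem.
Passing to upper left blocks does not increase border rank. So
$\tau(X,Y)\in\sigma_r$ for all pairs in $\cE_r$, and hence for all pairs in
its closure.
\end{proof}

In particular $\br(\tau(X,Y))\geq n+\frac12\rank\Omega$.

\section{Equality in Strassen's bound}\label{equality}

\subsection{A closed necessary condition}
Fix linear maps $\iota:K^{2k}\to V$ and $\pi:V\to K^{2k}$. Let $\cO$ be the
open set of pairs $(X,Y)$ for which $\pi\Omega\iota$ is invertible. On $\cO$
we have the regular function
$$
\Theta=\iota(\pi\Omega\iota)^{-1}\pi\in\End(V).
$$
Let $\dim H=k$, and consider the following conditions on maps $B_i:H\to V$
and $C_i:V\to H$, $i=1,2$:
\begin{gather}
(1-\Omega\Theta)B_i=0,\qquad (1-\Omega\Theta)(XB_2-YB_1)=0,\label{cB}\\
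C_i(1-\Theta\Omega)=0,\qquad (C_1Y-C_2X)(1-\Theta\Omega)=0,\label{cC}\\
C_1\Theta B_1=C_2\Theta B_2=C_1\Theta B_2+C_2\Theta B_1=0.\label{cBC}
\end{gather}

\begin{lemma}\label{closed}
Let $(X,Y)\in\cO$.
\begin{enumerate}
\item The blocks of any commuting extension of size $n+k$ satisfy
\eqref{cB}--\eqref{cBC} and $C_2\Theta B_1=-1$. Moreover
$(B_2,-B_1):H^2\to V$ is injective.
\item Suppose that $K$ is algebraically closed and
$(X,Y)\in\overline{\cE_{n+k}}$. Then \eqref{cB}--\eqref{cBC} have a solution
with $\ker B_1\cap\ker B_2=0$ and $\im C_1+\im C_2=H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e11}, $\Omega=\mathbf B\mathbf C$ with
$\mathbf B=(B_2,-B_1)$ and
$\mathbf C=\left(\begin{smallmatrix}C_1\\C_2\end{smallmatrix}\right)$.
The $2k\times2k$ matrices $\pi\mathbf B$ and $\mathbf C\iota$ have invertible
product, so both are invertible, and
$$
\mathbf C\Theta\mathbf B
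=\mathbf C\iota\,(\mathbf C\iota)^{-1}(\pi\mathbf B)^{-1}\,\pi\mathbf B=1.
$$
Thus $\mathbf B$ is injective, and the four blocks of this identity give
\eqref{cBC} and $C_2\Theta B_1=-1$. It also follows that
$\Omega\Theta\mathbf B=\mathbf B$ and $\mathbf C\Theta\Omega=\mathbf C$.
Together with \eqref{e12} and \eqref{e21}, these give \eqref{cB} and
\eqref{cC}.

(2) The conditions are unchanged when $B_i$ and $C_i$ are replaced by $B_ih$
and $h'C_i$, for independent $h,h'\in GL(H)$. Under the stated rank
assumptions they therefore depend only on two $k$-planes: the column space of
$\left(\begin{smallmatrix}B_1\\B_2\end{smallmatrix}\right)$ and the row space
of $(C_1,C_2)$. They define a closed subset of
$$
\cO\times G(k,V\op V)\times G(k,V^*\op V^*).
$$
Grassmannians are projective, so the image of this subset is closed in $\cO$.
By (1) the image contains $\cO\cap\cE_{n+k}$, hence it contains
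$\cO\cap\overline{\cE_{n+k}}$.
\end{proof}

\subsection{Extensions as invariant subspaces}\label{pairs}
Let $U$ have dimension $2k$, and let $S,T,G\in\End(U)$ satisfy
\begin{equation}\label{sylv}
GS-TG=1.
\end{equation}
Let $V=V_0\op\cdots\op V_4$ be the sum of five copies of $U$, so that $n=10k$.
Define $X$ and $Y$ to be zero on $V_4$, and on the other summands by
\begin{equation}\label{XY}
\begin{aligned}
X:\quad&V_0\xrightarrow{\ 1\ }V_1\xrightarrow{\ 1\ }V_2
\xrightarrow{\ G\ }V_3\xrightarrow{\ 1\ }V_4,\\
Y:\quad&V_0\xrightarrow{\ S\ }V_1\xrightarrow{\ S\ }V_2
\xrightarrow{TG}V_3\xrightarrow{\ T\ }V_4.
\end{aligned}
\end{equation}
The commutator $\Omega$ vanishes on every summand other than $V_1$, which it
maps to $V_3$ by $GS-TG=1$. So $\rank\Omega=2k$, and Strassen's bound reads
$r\geq 11k$.

\begin{definition}
A subspace $F\subset U$ is {\it admissible} if it has dimension $k$ and is
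invariant under both $S+T$ and $ST$. An admissible subspace is
{\it transverse} if the map $F\to U/F$ induced by $S$ is an isomorphism.
\end{definition}

\begin{proposition}\label{criterion}
Let $(X,Y)$ be given by \eqref{XY}.
\begin{enumerate}
\item Equivalence classes of commuting extensions of size $11k$ are in
bijection with transverse admissible subspaces of $U$.
\item If $K$ is algebraically closed and $\br(\tau(X,Y))\leq 11k$, then $U$
has an admissible subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
Take for $\iota$ the inclusion of $V_1$ and for $\pi$ the projection onto
$V_3$. Then $\Theta$ is the identity map $V_3\to V_1$, extended by zero, and
$\Omega\Theta$, $\Theta\Omega$ are the projections onto $V_3$, $V_1$
respectively.

Condition \eqref{cB} now says that the $B_i$ take values in $V_3=U$ and that
$B_2=TB_1$. Condition \eqref{cC} says that the $C_i$ factor through the
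projection onto $V_1=U$ and that $C_2=C_1S$. Write $B=B_1:H\to U$ and
$C=C_1:U\to H$. Then \eqref{cBC} becomes
\begin{equation}\label{three}
CB=0,\qquad C\,ST\,B=0,\qquad C(S+T)B=0.
\end{equation}
The rank assumptions of lemma \ref{closed}(2) mean that $B$ is injective and
$C$ is surjective. In that case $F=\im B$ equals $\ker C$, and \eqref{three}
says that $F$ is admissible. With proposition \ref{border}, this proves (2).

For an actual extension we also have $CSB=-1$, so $F$ is transverse. The
subspace $F$ determines $B$ up to $GL(H)$. Since $U=F\op SF$, the equations
$CB=0$ and $CSB=-1$ then determine $C$. Finally \eqref{e12} reduces to
$B_2D_1-B_1D_2=0$, which forces $D_1=D_2=0$ by lemma \ref{closed}(1). Hence
$F$ determines the extension up to equivalence.

Conversely, let $F$ be admissible and transverse. Put $H=F$, let $B$ be the
inclusion, and define $C$ by $CB=0$, $CSB=-1$. Then \eqref{three} holds, so
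$$
\begin{pmatrix}C\\ CS\end{pmatrix}\begin{pmatrix}TB&-B\end{pmatrix}=1.
$$
Both factors are square, so their product in the other order is also the
identity: $TBC-BCS=1$. Regard $B_1=B$, $B_2=TB$ as maps into $V_3$, and
$C_1=C$, $C_2=CS$ as maps on $V_1$ extended by zero. Put $D_1=D_2=0$. We have
just checked \eqref{e11}. Equations \eqref{e12} and \eqref{e21} follow from
\eqref{XY}, and \eqref{e22} holds because the $C_i$ vanish on $V_3$.
\end{proof}

\subsection{Example: companion matrices}\label{companion}
Let $W$ be a vector space and $\alpha,\beta\in\End(W)$. On $U=W\op W$ define
\begin{equation}\label{comp}
\begin{gathered}
S(u,u')=(-\beta u',\,u+\alpha u'),\qquad
T(u,u')=(\alpha u+\beta u',\,-u),\\
G(u,u')=(u',0).
\end{gathered}
\end{equation}
Direct substitution gives
$$
GS-TG=1,\qquad S+T=\alpha\op\alpha,\qquad ST=\beta\op\beta.
$$
If $Z\in\End(W)$ commutes with $\alpha$ and $\beta$, its graph $F$ is therefore
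admissible. Identify $F$ with $W$ by the first projection, and $U/F$ with $W$
by $(u,u')\mapsto u'-Zu$. The map $F\to U/F$ induced by $S$ is then
\begin{equation}\label{graph}
1+\alpha Z+\beta Z^2.
\end{equation}

\section{Universality of minimal extensions}\label{statement}

The family \eqref{XY} is large enough to encode every system of equations.

\begin{theorem}\label{main}
For all $m,\ell\geq1$ there is an integer $k=O(m^5+\ell m^2)$ with the
following property. To any quadratic forms $q_1,\dots,q_\ell$ in
$v_0,\dots,v_m$ over any field $K$ one can attach a pair $(X,Y)$ of
$10k\times10k$ matrices, with commutator of rank $2k$, such that:
\begin{enumerate}
\item Equivalence classes of commuting extensions of $(X,Y)$ of size $11k$
over $K$ are in bijection with the common zeros $v\in K^{m+1}$ of the $q_j$
that have $v_0=1$.
\item Suppose that $K$ is algebraically closed. Then $\br(\tau(X,Y))=11k$ if
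the $q_j$ have a common zero in $\PP^m$, and $\br(\tau(X,Y))>11k$ otherwise.
\item The entries of $X$ and $Y$ are affine-linear functions, defined over
$\ZZ$, of the coefficients of the $q_j$. These functions do not depend on $K$
and can be computed in time polynomial in $m$ and $\ell$.
\end{enumerate}
\end{theorem}

We give the proof in \S\ref{construction}. In view of proposition
\ref{criterion}, the task is to find a solution of \eqref{sylv} whose
admissible subspaces correspond to the common zeros of the $q_j$ in $\PP^m$,
the transverse ones being those off the hyperplane $v_0=0$.

\section{Complexity and defining equations}\label{consequences}

\subsection{Complexity}
Fix a field $K$. Inputs are integers written in binary and interpreted in $K$,
and reductions are polynomial-time many-one reductions. {\it Polynomial
feasibility} over $K$ is the problem of deciding whether given polynomials
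have a common zero with coordinates in $K$.

This problem is NP-hard for every $K$. Indeed, given a Boolean circuit made of
NAND gates, introduce a variable $v_i$, $i\geq1$, for each input and each
gate. Impose
\begin{equation}\label{boolean}
v_i^2=v_0v_i,\qquad v_0v_h=v_0^2-v_iv_j,\qquad v_0v_{\rm out}=v_0^2,
\end{equation}
the first equation for every $i$, and the second for every gate $h$ with
inputs $i,j$. The solutions with $v_0=1$ are the accepting computations. Note
also that the only solution with $v_0=0$ is $v=0$.

\begin{corollary}\label{complete}
For every field $K$ and every $p\geq2$, deciding whether $p$ given matrices
have a commuting extension over $K$ of size at most a given $r$ is
polynomial-time equivalent to polynomial feasibility over $K$. This remains
true for pairs with $r=n+\frac12\rank[X,Y]=11n/10$.
\end{corollary}

\begin{proof}
We may assume $n\leq r<2n$, the answer being known otherwise. The existence of
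an extension is then a system of quadratic equations of polynomial size.

Conversely, introducing a variable for each intermediate product turns any
system into one of degree at most two, with a bijection between the solution
sets. Homogenize its equations to quadratic forms and apply theorem
\ref{main}. For $p>2$, append zero matrices, which can be extended by zero.
\end{proof}

Thus the problem is NP-complete over every finite field and
$\exists\mathbb R$-complete over $\mathbb R$. Over $\mathbb Q$ it is equivalent
to Hilbert's tenth problem for $\mathbb Q$.

\begin{corollary}\label{borderhard}
Let $K$ be algebraically closed. Given $n\times n$ integer matrices $X,Y$, it
is NP-hard to decide whether $\tau(X,Y)\in K^3\ot K^n\ot K^n$ has border rank
$n+\frac12\rank[X,Y]$.
\end{corollary}

\begin{proof}
Apply theorem \ref{main}(2) to the system \eqref{boolean}.
\end{proof}

\begin{remark}
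Theorem \ref{main} also shows that the least size of an extension depends on
the field. For every number field $K_0$ there is a pair of integer matrices
that attains Strassen's bound over a field $K$ of characteristic zero exactly
when $K_0$ embeds in $K$. One encodes the minimal polynomial of a primitive
element.
\end{remark}

\subsection{Degrees of equations}
The tensors of theorem \ref{main} all satisfy Strassen's rank condition for
$\sigma_{11k}$. Some of the further equations needed to cut out this variety
must have very large degree.

\begin{corollary}
Let $K=\mathbb C$. There is a constant $c>0$ such that, for infinitely many
$n$, every set of polynomials whose zero set is
$\sigma_{11n/10}\subset\mathbb C^3\ot\mathbb C^n\ot\mathbb C^n$ contains one
of degree at least $2^{cn^{1/5}}$.
\end{corollary}

\begin{proof}
Take $\ell=m+1$, so that $n=O(m^5)$. The map
$(q_1,\dots,q_\ell)\mapsto\tau(X,Y)$ is affine-linear. By theorem
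\ref{main}(2), the preimage of $\sigma_{11k}$ is the zero set of the resultant
of $m+1$ quadratic forms in $m+1$ variables. This resultant is irreducible of
degree $(m+1)2^m$ \cite[Chapter 13]{GKZ}. One of the given polynomials pulls
back to a nonzero polynomial, which must be a multiple of the resultant.
\end{proof}

\section{Construction of the operators}\label{construction}

We now prove theorem \ref{main}. All spaces below have evident bases, and all
maps not involving the $q_j$ have integer matrices in these bases.

\subsection{Quadrics as pairs of subspaces}
This step is a variant of the construction in \cite{Re}, padded so that the
subspaces have half the ambient dimension.

Let $M_0=K^{m+1}$, with basis $f_0,\dots,f_m$, and let $L_0$ be the space of
symmetric matrices $x=(x_{ij})_{0\leq i,j\leq m}$. Write $\dim L_0=a+1$. For
each $q_j$ let $\hat q_j$ be the linear form on $L_0$ with the same
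coefficients, so that $\hat q_j(vv^t)=q_j(v)$. Put
$$
L=L_0\op L_1,\quad L_1=K^{a-1},\qquad M=M_0\op M_1,\quad M_1=K^{m-1}.
$$
Then $\dim L=2a$ and $\dim M=2m$. Let $\phi_1,\dots,\phi_{w-1}:L\to M$ be the
list of the following maps on $L_0$, each extended by zero on $L_1$:
\begin{enumerate}
\item[(i)] $x\mapsto xf_i$, for $0\leq i\leq m$;
\item[(ii)] $x\mapsto\hat q_j(x)f_0$ and $x\mapsto\hat q_j(x)f_1$, for
$1\leq j\leq\ell$;
\item[(iii)] the matrix units of $\Hom(L_0,M_1)$.
\end{enumerate}
Note that $w>m$ and $w=O(m^3+\ell)$.

\begin{lemma}\label{quiver}
The pairs of subspaces $L'\subset L$, $M'\subset M$ with $\dim L'=a$,
$\dim M'=m$ and $\phi_i(L')\subset M'$ for all $i$ are exactly the pairs
$$
L_v=K\,vv^t\op L_1,\qquad M_v=Kv\op M_1,
$$
where $[v]\in\PP^m(K)$ is a common zero of the $q_j$.
\end{lemma}

\begin{proof}
The pairs $(L_v,M_v)$ have the required properties. Let $(L',M')$ be any such
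pair. Since $a>\dim L_1$, the projection $L_0'$ of $L'$ to $L_0$ is nonzero.
The maps (iii) then give $M_1\subset M'$, so $M'=M_v$ for some nonzero
$v\in M_0$. By (i), every $x\in L_0'$ has all its columns in $Kv$. Being
symmetric, $x$ is a multiple of $vv^t$. Thus $L'\subset L_v$, and the
dimensions agree. By (ii), the line $Kv$ contains both $q_j(v)f_0$ and
$q_j(v)f_1$, so $q_j(v)=0$.
\end{proof}

\subsection{The operators $S$, $T$, $G$}
Let $e_1,\dots,e_w$ be the basis of $K^w$, and set
$$
U=M\op(K^w\ot L),\qquad k=m+wa.
$$
Then $\dim U=2k$ and $k=O(m^5+\ell m^2)$. We first define operators on the two
summands.

Order the basis of $M$ so that $M=K^m\op K^m$, with second summand
$M^\infty=\langle f_1,\dots,f_m\rangle$. Let $N(u,u')=(0,u)$, so that
$\ker N=\im N=M^\infty$, and put
$$
S_M=1+N,\qquad T_M=1-N,\qquad G_M(u,u')=(u',0).
$$
Then
$$
G_MS_M-T_MG_M=1,\qquad S_M+T_M=2,\qquad S_MT_M=1.
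$$

Order the basis of $L$ so that $L=K^a\op K^a$, with second summand
$L^\infty=\{x\in L_0\mid x_{00}=0\}$. Let $J\in\End(K^w)$ be the shift given by
$Je_i=e_{i+1}$ for $i<w$ and $Je_w=0$, and put
$$
\alpha_0=J^t+J,\qquad \beta_0=J^tJ.
$$
Thus $\beta_0$ fixes $e_1,\dots,e_{w-1}$ and kills $e_w$. Let $S_L,T_L,G_L$ be
the operators \eqref{comp} on $K^w\ot L$, with $W=K^w\ot K^a$,
$\alpha=\alpha_0\ot1$ and $\beta=\beta_0\ot 1$. Then
$$
G_LS_L-T_LG_L=1,\qquad S_L+T_L=\alpha_0\ot1,\qquad S_LT_L=\beta_0\ot1.
$$
For an indeterminate $\lambda$ we get
$$
(\lambda-S_L)(\lambda-T_L)=\big((\lambda-J^t)(\lambda-J)\big)\ot1.
$$
Taking determinants shows that $S_L$ and $T_L$ are nilpotent.

To couple the two summands, define $\delta:K^w\ot L\to M$ by
$$
\delta(e_i\ot x)=\phi_i(x)\quad(i<w),\qquad \delta(e_w\ot x)=0.
$$
Let $s,g\in\Hom(K^w\ot L,M)$ be the solutions of
\begin{equation}\label{coupling}
S_Ms-sT_L=-\delta,\qquad T_Mg-gS_L=G_Ms+sG_L.
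\end{equation}
These exist and are unique. Indeed, $N$, $S_L$, $T_L$ are nilpotent, and left
and right multiplications commute. So each left-hand side is a unipotent
operator, defined over $\ZZ$, applied to the unknown. Now put
$$
S=\begin{pmatrix}S_M&s\\0&S_L\end{pmatrix},\qquad
T=\begin{pmatrix}T_M&-s\\0&T_L\end{pmatrix},\qquad
G=\begin{pmatrix}G_M&g\\0&G_L\end{pmatrix}.
$$
By \eqref{coupling} we have $GS-TG=1$ and
\begin{equation}\label{sumprod}
S+T=\begin{pmatrix}2&0\\0&\alpha_0\ot1\end{pmatrix},\qquad
ST=\begin{pmatrix}1&\delta\\0&\beta_0\ot1\end{pmatrix}.
\end{equation}

\subsection{The admissible subspaces}

\begin{lemma}\label{admissible}
The admissible subspaces of $U$ are exactly the spaces
$$
F_v=M_v\op(K^w\ot L_v),
$$
where $[v]\in\PP^m(K)$ is a common zero of the $q_j$. The space $F_v$ is
transverse if and only if $v_0\neq0$.
\end{lemma}

\begin{proof}
By \eqref{sumprod}, the operator $ST-1$ kills $M$, maps $e_i\ot L$ into $M$ by
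$\phi_i$ for $i<w$, and acts as $-1$ on $e_w\ot L$. Hence $P=(ST-1)^2$ is the
coordinate projection onto $e_w\ot L$.

The matrix $\alpha_0$ is symmetric and tridiagonal, with ones next to the
diagonal. So $e_w,\alpha_0e_w,\dots,\alpha_0^{w-1}e_w$ is a basis of $K^w$, and
the matrices $\alpha_0^i\,e_we_w^t\,\alpha_0^j$ span $\End(K^w)$. It follows
that the operators $(S+T)^iP(S+T)^j$ span $0\op(\End(K^w)\ot1)$. A subspace
invariant under $S+T$ and $ST$ therefore has the form
$$
F=M'\op(K^w\ot L').
$$
By \eqref{sumprod}, a subspace of this form is invariant if and only if
$\phi_i(L')\subset M'$ for all $i$.

The condition $\dim F=k$ reads $\dim M'-m=w(a-\dim L')$. The left side has
absolute value at most $m<w$, so both sides vanish. The first assertion now
follows from lemma \ref{quiver}.

The map $F_v\to U/F_v$ induced by $S$ is block triangular. Its diagonal blocks
are the maps
$$
M_v\to M/M_v,\qquad K^w\ot L_v\to K^w\ot(L/L_v)
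$$
induced by $N$ and $S_L$, and both are square. If $v_0=0$, then $Nv=0$, so the
first block is singular.

Suppose that $v_0\neq0$. Then $M=M_v\op M^\infty$ and $N$ maps $M_v$ onto
$M^\infty$, so the first block is invertible. Also $L=L_v\op L^\infty$, so
$L_v$ is the graph of some $Z\in\End(K^a)$. By \eqref{graph}, the second block
is
$$
1+\alpha_0\ot Z+\beta_0\ot Z^2=(1+J^t\ot Z)(1+J\ot Z).
$$
Both factors are unipotent, so this block is invertible as well.
\end{proof}

\subsection{End of the proof}
Let $(X,Y)$ be the pair \eqref{XY} attached to $S,T,G$. Part (1) of theorem
\ref{main} follows from proposition \ref{criterion}(1) and lemma
\ref{admissible}.

For part (3), observe that $\delta$ is affine-linear in the coefficients of
the $q_j$. The unipotent operators in \eqref{coupling} are integer matrices of
polynomial size that do not involve the $q_j$. Their inverses are integral and
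can be computed in polynomial time. Thus $s$ and $g$ are affine-linear over
$\ZZ$ in the coefficients. So is the off-diagonal block $T_Mg-sG_L$ of $TG$,
and the remaining blocks of $X$ and $Y$ are constant.

Finally let $K$ be algebraically closed. We have $\br(\tau(X,Y))\geq 11k$ by
Strassen's bound. If equality holds, the $q_j$ have a common zero in $\PP^m$,
by proposition \ref{criterion}(2) and lemma \ref{admissible}. If they have a
common zero with $v_0\neq0$, equality holds by part (1) and proposition
\ref{border}.

There remains the case of a common zero with $v_0=0$. The set of tuples
$([v],q_1,\dots,q_\ell)$ with all $q_j(v)=0$ is a vector bundle over $\PP^m$.
It is irreducible, so its open subset $v_0\neq0$ is dense. The condition
$\tau(X,Y)\in\sigma_{11k}$ is closed by part (3), and it holds on this subset.
Hence it holds on the whole bundle, which proves (2).\qed

\end{document}
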